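\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[left=25mm,right=25mm,top=32mm,bottom=34mm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[bookmarksnumbered=true]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fP}{\mathfrak P}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dlog}{dlog}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
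\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[A uniform Frobenius test for local stability]
{A uniform Frobenius test for local stability in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Local stability, Frobenius base change, log canonical thresholds,
pluricanonical maps, Cartier operator}

\begin{document}
\begin{abstract}
Hu and Zong proved that a family over a smooth curve germ in
characteristic $p$ stays locally stable under every finite base change
exactly when it does so under every power of Frobenius. We show that one
power suffices, with a bound on its degree that depends only on the
relative dimension $d$. If the Frobenius pullback of one degree
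$p^n\geq q(d)$ is locally stable, then so is every finite pullback. In
particular, the first Frobenius pullback decides the question whenever
$p$ is large compared with $d$. Examples show that $q(d)$ must grow at
least doubly exponentially.

The proof establishes two results in every dimension and every positive
characteristic: a uniform gap below one for log canonical thresholds, and
a uniform bound for the birationality of pluricanonical maps. It does not
use the minimal model program, and it uses resolution of singularities
only for surfaces. The optimal value of $q(d)$ is not determined.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A flat family over a smooth curve germ is locally stable when its total
space and its closed fiber form a log canonical pair. Moduli theory needs
this property to survive base change, and in positive characteristic it
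may fail to do so. Hu and Zong \cite[Theorem~1.1]{HZ} found an exact
criterion: the property survives all finite base changes if and only if it
survives all powers of Frobenius.

Their criterion is an infinite list of conditions. They note that their
argument does not bound the number of stages to be tested
\cite[Remark~6.2]{HZ}. They also show, by examples of relative dimension
$p$, that the first stage is not enough \cite[Proposition~8.1]{HZ}, and
they leave open whether this can happen in a fixed dimension for
arbitrarily large $p$. We replace the infinite list by a single condition,
of a degree that depends only on the dimension. No hypothesis on the
family is added.

\subsection{The main theorem}

The setting is that of \cite{HZ}. The field $k$ is algebraically closed of
characteristic $p>0$, and $C=\Spec\cO_{\overline C,c}$ is the germ of a
smooth $k$-curve at a closed point. A \emph{family} is a flat separated
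morphism $X\to C$, obtained by localizing one of finite type, with $X$
integral and with geometrically integral generic fiber. It need not be
proper. Its closed fiber is denoted by $D$. Put
\[
 C_n=C^{1/p^n},\qquad X_n=X\times_CC_n,\qquad D_n=(X_n)_{c_n}.
\]
Fiber products are not normalized. Log canonicity includes normality and
the $\Q$-Cartier condition. It is tested on all divisors over the total
space, including those that dominate $C$.

\begin{theorem}\label{thm:main}
For every $d$ there is an integer $q(d)\geq2$, independent of $k$ and of
$p$, such that the following conditions are equivalent for every family
$X\to C$ of relative dimension $d$.
\begin{enumerate}
\item[(i)] For every finite dominant base change $(C',c')\to(C,c)$ by a
smooth curve, the pair $(X',D')=(X\times_CC',X'_{c'})$ is log canonical.
\item[(ii)] The pair $(X_n,D_n)$ is log canonical for every $n\geq0$.
\item[(iii)] The pair $(X_n,D_n)$ is log canonical for one $n$ with
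$p^n\geq q(d)$.
\end{enumerate}
\end{theorem}

The equivalence of (i) and (ii) is the theorem of Hu and Zong. We prove
directly that (iii) implies (i).

\begin{corollary}[The first Frobenius pullback]\label{cor:first}
Suppose that $p\geq q(d)$. A family of relative dimension $d$ is locally
stable after every finite base change if and only if $(X_1,D_1)$ is log
canonical.
\end{corollary}

Thus the dimension of the examples in \cite[Proposition~8.1]{HZ} has to
grow with $p$. The stage $n=1$ cannot be lowered to $n=0$, even for $d=2$
and large $p$, by \cite[Proposition~3.1]{HZ}. We also show that
$q(d)>2^{2^{d-1}-1}$ for $d\geq2$.

Theorem~\ref{thm:main} rests on the next two results. Their constants are
again independent of the characteristic.

\begin{theorem}[Gap below one]\label{thm:gap}
For every $n$ there is an integer $N(n)\geq1$ with the following property.
Let $X$ be a normal integral scheme essentially of finite type over $k$,
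with $\trdeg_kk(X)=n$ and $K_X$ $\Q$-Cartier. Let $D$ be an effective
Cartier divisor. If $(X,\gamma D)$ is log canonical for some
$\gamma>1-1/N(n)$, then $(X,D)$ is log canonical.
\end{theorem}

\begin{theorem}[Uniform birationality]\label{thm:pluri}
For every $n$ there is an integer $m_0(n)$ such that $|mK_V|$ defines a
birational map for every smooth projective $k$-variety $V$ of general type
and dimension $n$, and every $m\geq m_0(n)$.
\end{theorem}

\subsection{Relation to previous work}

Benozzo--Posva \cite{BP} and Posva \cite{Pos} reduce base change of local
stability to Frobenius base change, also for families with boundary. Like
\cite{HZ}, their reductions involve all Frobenius powers. For surfaces
over imperfect fields of characteristic $p>3$, Sato \cite{Sat} gives a
criterion for geometric log canonicity which assumes that the residue
fields of the nonsmooth points are separable.

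In characteristic zero, Theorem~\ref{thm:pluri} is due to
Hacon--McKernan, Takayama and Tsuji \cite{HM,Tak,Tsu}, and
Theorem~\ref{thm:gap} is a case of the ascending chain condition of
Hacon--McKernan--Xu \cite{HMX2}. In positive characteristic, see Ekedahl
\cite{Eke} for pluricanonical maps of surfaces and Birkar \cite{Bir} for
thresholds on threefolds with $p>5$.

Several ideas below come from earlier work. Proving birational boundedness
at a normalized scale and then applying a chain condition is the strategy
of \cite{HMX1}. Fibrations arising from small Seshadri constants appear in
characteristic zero in \cite{HK}. Our scale is essentially the inverse of
a Frobenius--Seshadri constant \cite{MS}. We use degree bounds for
Frobenius roots as in \cite{BMS}, restriction of $p^{-e}$-linear maps as
in \cite{Fed,Sch}, and Jacobians as test elements as in \cite{HH}. The
definition of log discrepancies by the Cartier operator is Canton's
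\cite{Can}; see also Temkin's K\"ahler seminorm \cite{Tem}.
Proposition~\ref{prop:closed} is a form of inversion of adjunction, which
in characteristic zero is due to Kawakita \cite{Kaw}.

\subsection{Outline of the proof}

Enlarge the ground field so that the generic point of $C$ becomes a closed
point, with fiber $\mathcal D$ in a total space $\mathcal X$. If $X_n$ is
log canonical, then so is $(\mathcal X,(1-p^{-n})\mathcal D)$.
Theorem~\ref{thm:gap} raises the coefficient to one. An extension argument
then carries log canonicity to every base change.

For Theorem~\ref{thm:gap}, suppose that $(X,D)$ is not log canonical. If a
log canonical modification existed, we could apply a logarithmic version
of Theorem~\ref{thm:pluri} to one of its divisors $E$ and obtain
\begin{equation}\label{eq:intro}
 A(E;X,0)\leq n\,m_0(n-1)\cdot\bigl(-A(E;X,D)\bigr),
\end{equation}
where $A$ denotes the log discrepancy. This inequality gives the gap. We
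construct $E$ without the modification, by proving two statements together
by induction on the dimension.

The first says that finitely many divisors test whether a pluricanonical
form is log canonical (Theorem~\ref{thm:finite}). Uniform birationality in
lower dimension shows that there are only finitely many candidates. An
argument on a surface and a dimension count show that they suffice.

The second is uniform birationality for algebras of log canonical forms
that are stable under the Cartier operator (Theorem~\ref{thm:bir}). A
sequence of counterexamples would carry fibrations with bounded generic
fibers. The first statement attaches one fixed polyhedron to these fibers,
and Maclagan's theorem on monomial ideals gives a contradiction.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the conventions on forms and valuations.
Section~\ref{sec:examples} gives the lower bound for $q(d)$.
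Section~\ref{sec:stable} treats rings stable under the Cartier operator.
The induction occupies Sections~\ref{sec:finite} and~\ref{sec:bir}.
Section~\ref{sec:proof} proves Theorems~\ref{thm:gap} and~\ref{thm:main}
and states what remains open.

\section{Preliminaries and conventions}\label{sec:prelim}

\subsection{Forms and the Cartier operator}

A \emph{function field} is a finitely generated extension of $k$, and
$q=p^e$ denotes a power of $p$. Let $L$ be a function field of
transcendence degree $n$, and put $\omega_L=\Omega^n_{L/k}$. An element of
$\omega_L^m=\omega_L^{\otimes m}$ is a \emph{form of weight $m$}.
Differentials are taken over $k$ even when $L$ is viewed over a larger
subfield $K$. A regular $K$-variety is essentially smooth over $k$, so
regularity of a form on it is meaningful.

Let $T\colon\omega_L\to\omega_L$ be the Cartier operator. For
$0\neq\theta\in\omega_L$ put $\Phi_\theta(f)=T(f\theta)/\theta$. If
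$x=(x_1,\dots,x_n)$ is a $p$-basis and $dx=dx_1\wedge\dots\wedge dx_n$,
then
\begin{equation}\label{eq:roots}
 f=\sum_{0\leq\nu_i<q}f_\nu^qx^\nu,\qquad
 f_\nu=\Phi_{dx}^e(fx^{q-1-\nu}).
\end{equation}
The operator $T$ preserves regular forms and fixes
$\dlog x=dx/(x_1\cdots x_n)$. On a regular affine scheme whose canonical
module is generated by $\theta$, the map $\Phi_\theta^e$ generates the
module of $q^{-1}$-linear maps.

Extend $T$ to $\bigoplus_{m\in\Z}\omega_L^m$ by
$T(\xi^p\theta)=\xi T(\theta)$, and by zero in weights not congruent to
$1$ modulo $p$. When variables $\tau=(\tau_1,\dots,\tau_l)$ are adjoined,
put $T(\xi\tau^{pj})=T(\xi)\tau^j$, with value zero on other multidegrees.
If $y$ denotes $\theta$ as an element of weight one, the resulting graded
ring has fraction field $\LL=L(y,\tau)$, and
\[
 T=\Phi_\Theta,\qquad
 \Theta=y^{-1}\theta\wedge\dlog y\wedge\dlog\tau\in\omega_{\LL}.
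\]
A $k$-subalgebra $S\subset\LL$ is \emph{stable} if $T(S)\subset S$, and
\emph{big} if its fraction field is $\LL$. It is \emph{generically of
finite type} if $S[1/f]$ is essentially of finite type over $k$ for some
$0\neq f\in S$. This holds for a big $K$-subalgebra of a finitely
generated $K$-subalgebra of $\LL$. Elements of graded rings are understood
to be homogeneous whenever weights or log discrepancies are mentioned.

\subsection{Log discrepancies of valuations}

Valuations are real and trivial on $k$. A valuation \emph{of $L/K$} is one
that is trivial on $K$. A \emph{divisor} is a divisorial valuation with
value group $\Z$. Following \cite{Can}, put
\begin{equation}\label{eq:A}
 A_w(\theta)=\frac1{p-1}\sup\{w(h):\Phi_\theta(h)=1\}\in\R\cup\{\infty\}.
\end{equation}
Since $\Phi_{f\theta}(h)=\Phi_\theta(hf^{1-p})$, we have
$A_w(f\theta)=w(f)+A_w(\theta)$. So we may set
$A_w(f\theta^m)=w(f)+mA_w(\theta)$ for $m\geq0$, and for all $m$ when
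$A_w(\theta)$ is finite. Taking $h=f/\Phi_\theta(f)^p$ in \eqref{eq:A}
gives
\begin{equation}\label{eq:contract}
 A_w(T\xi)\geq A_w(\xi)/p.
\end{equation}
Taking $h=1$ gives $A_w(\dlog x)\geq0$. Hence a form that is regular on a
regular model has $A_w\geq0$ for every $w$ centered there.

Let $E$ be a divisor with uniformizer $\pi$, and let $x_2,\dots,x_n$ lift
a $p$-basis of $\kappa(E)$. By \eqref{eq:roots}, the form
$\dlog(\pi,x_2,\dots,x_n)$ has $A_E=0$. Thus $A_E$ is the usual log
discrepancy: if $\xi$ generates $m(K_X+D)$, then $A_E(\xi)=mA(E;X,D)$.
A form is \emph{lc over $K$} if $A_w\geq0$ for all valuations $w$ of
$L/K$.

For a valuation $w$ of $\LL$ put $b(w)=A_{w|L}(\theta)-w(y)$. By
\eqref{eq:A},
\begin{equation}\label{eq:b}
 b(w)\leq A_w(\Theta),\qquad
 A_{w|L}(\xi)=w(\xi)+m\,b(w)\quad(\xi\in\omega_L^m,\ m\geq0).
\end{equation}

\begin{lemma}\label{lem:finiteA}
Suppose that $A_w(\theta)<\infty$. Then the restriction of $w$ to a
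subfield $L_0\supset k$ of finite index also has finite log discrepancies.
If $w$ is discrete and nontrivial, then it is divisorial.
\end{lemma}

\begin{proof}
By \eqref{eq:contract}, the maps $f\mapsto f_\nu$ are continuous. So the
completion satisfies $[\widehat L:\widehat L^p]=p^n$. The same then holds
for $\widehat L_0$, over which $\widehat L$ is finite. A $p$-basis of
$L_0$ therefore remains a $p$-basis of $\widehat L_0$, and its coordinate
maps are continuous. This proves the first assertion. If
$\widehat L=\kappa(\!(\pi)\!)$, then $[\kappa:\kappa^p]=p^{n-1}$, which
forces $\trdeg_k\kappa=n-1$.
\end{proof}

For vertical divisors, the next lemma is \cite[Proposition~5.1]{HZ}.

\begin{lemma}\label{lem:frob}
Let $(t,x)$ be a $p$-basis of $L$, and let $L'=L(z)$ with $z^p=t$. Then
$A_w(\dlog(z,x))\leq A_{w|L}(\dlog(t,x))$ for every valuation $w$ of $L'$.
\end{lemma}

\begin{proof}
Let $\Phi'$ and $\Phi$ be the maps attached to the two forms, and let
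$\mathrm{pr}\colon L'=\bigoplus_{i<p}Lz^i\to L$ be the projection. On
monomials one checks that $\Phi'=\Phi'\circ\mathrm{pr}$ and
$\Phi=\mathrm{pr}\circ\Phi'|_L$. If $\Phi'(h)=1$ and
$h_0=\mathrm{pr}(h)$, then $\Phi(h_0)=\Phi(h^ph_0^{1-p})=1$. One of these
two arguments has value at least $w(h)$.
\end{proof}

\subsection{Residues}

A form $\xi$ with $A_E(\xi)=0$ has a nonzero Poincar\'e residue
$\res_E\xi$ on $\kappa(E)$. In general its \emph{initial form} is
\[
 \ini_E(\xi)=\res_E(\xi/\pi^a)\,\pi^a
 \in\omega_{\kappa(E)}^m[\pi^{\pm1}],\qquad a=A_E(\xi),
\]
where $\pi$ is regarded as an adjoined variable. Initial forms are
multiplicative. By \eqref{eq:roots}, $\ini_E(T\xi)=T(\ini_E\xi)$ whenever
the right side is nonzero.

\begin{lemma}\label{lem:flag}
Let $E$ be a divisor of $L/K$ and $F$ a divisor of $\kappa(E)/K$. Fix a
proper model of $L/K$ and finitely many nonzero forms. There are divisors
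$E_l$ of $L/K$, for $l\geq1$, with the same center as $F$ on the model,
such that the given forms satisfy
\[
 A_{E_l}(\xi)=lA_E(\xi)+c(\xi).
\]
Here $c(\xi)$ is independent of $l$, and equals $A_F(\res_E\xi)$ if
$A_E(\xi)=0$.
\end{lemma}

\begin{proof}
Adjoin to $K$ lifts of a transcendence basis of $\kappa(F)/K$. Then $L$ is
the function field of a surface. By resolution for excellent surfaces
\cite{Lip}, there is a regular projective surface, mapping to the given
model, on which $E$ and the divisors of the forms have simple normal
crossings. Now $F$ is a closed point of $E$. Take for $E_l$ the monomial
valuation at this point with weights $(l,1)$.
\end{proof}

\begin{lemma}\label{lem:facet}
Let $G$ be a graded domain, and let $\ell_1,\dots,\ell_s$ be homomorphisms
from its group of nonzero homogeneous fractions to $\Z$. Let $G^+$ be the
set of elements of $G$ on which all $\ell_i$ are nonnegative, and assume
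that $G^+$ generates this group. Suppose that $\ell_1$ is
\emph{irredundant}: some $\xi\in G$ has $\ell_1(\xi)<0\leq\ell_i(\xi)$ for
all $i>1$.

Given $0\neq c\in G$ and finitely many fractions $h_j$ with
$\ell_1(h_j)=0$, there is an element $a$ with $\ell_1(a)=0$ such that $a$
and all $ah_j$ lie in $G^+\cap cG$.
\end{lemma}

\begin{proof}
Choose $a_0\in G^+$ such that $a_0/c$, $a_0h_j$ and $a_0h_j/c$ lie in
$G^+$. Take $a=a_0^{-\ell_1(\xi)}\xi^{\ell_1(a_0)}$.
\end{proof}

\section{Counterexamples below a doubly exponential degree}
\label{sec:examples}

Define Sylvester's sequence by $s_1=2$ and $s_{i+1}=s_1\cdots s_i+1$, and
put $P_d=s_1\cdots s_d$. Then $P_d\geq2^{2^{d-1}}$ and
$\sum_{i\leq d}1/s_i=1-1/P_d$. We combine the construction of
\cite[Section~8]{HZ} with the extremal polynomial of \cite{Kol}.

\begin{proposition}\label{prop:example}
Let $d\geq2$ and $p\nmid P_d$, and let $N$ be least with $p^N>P_d$. The
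family
\[
 X=\Spec\frac{k[t]_{(t)}[x^{\pm1},y_1,\dots,y_d]}
 {(t-x^{p^N}-y_1^{s_1}-\dots-y_d^{s_d})}\longrightarrow\Spec k[t]_{(t)}
\]
has regular total space and smooth closed fiber. The pair $(X_n,D_n)$ is
log canonical for $n<N$ and is not log canonical for $n=N$. Consequently
$q(d)>P_d/2$.
\end{proposition}

\begin{proof}
Eliminating $t$ shows that $X$ is regular and flat over the base. The
generic fiber is geometrically integral, because $\sum y_i^{s_i}$ is not a
$p$-th power. The family is smooth where $y\neq0$, and in particular along
$D$. For $n\leq N$, the substitution $y_0=t^{1/p^n}-x^{p^{N-n}}$ makes
$X_n$ a localization of $S_n\times\mathbb G_m$, where
\[
 S_n=\{y_0^{s_0}=y_1^{s_1}+\dots+y_d^{s_d}\},\qquad s_0=p^n.
\]
The generic point of $\{0\}\times\mathbb G_m$ survives the localization.
The hypersurface $S_n$ is smooth outside the origin, hence normal.

Every sum of some of the monomials of this equation defines a smooth or
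empty hypersurface in the torus. So a smooth toric modification refining
the Newton fan is a log resolution of $(\mathbb A^{d+1},S_n)$. The toric
divisor with weights $w_i$ has log discrepancy $\sum w_i-\min s_iw_i$. If
$\sum_{i=0}^d1/s_i\geq1$, all these numbers are nonnegative, and $S_n$ is
log canonical by adjunction. Otherwise the divisor with weights
proportional to $1/s_i$ has negative log discrepancy. It meets the strict
transform of $S_n$ transversally, so $S_n$ is not log canonical. The first
case occurs exactly when $p^n\leq P_d$.

For the last assertion, take a prime between $P_d/2$ and $P_d$.
\end{proof}

For example, the first Frobenius test fails for surfaces in characteristic
$5$ and for threefolds in characteristic $41$.

\section{Rings stable under the Cartier operator}\label{sec:stable}

\subsection{Jacobians and admissible valuations}

\begin{lemma}\label{lem:jac}
Let $S\subset\LL$ be big and stable, let $s$ be a $p$-basis of $\LL$
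contained in $S$, and put $J=ds/\Theta$. For every $0\neq f\in S$ there is
$\epsilon>0$ such that $J\in T^e(f^{\lceil\epsilon q\rceil}S)$ for all
large $e$. In particular, $J\in S$.
\end{lemma}

\begin{proof}
Choose $0\neq c\in S$ with $cJ\in S$. Since $\LL$ is algebraic over
$k(s)$, the element $cf$ divides in $S$ a nonzero polynomial $P\in k[s]$.
Let $l\geq1$ and $l\deg P<q$. By \eqref{eq:roots} there is a scalar
multiple $\mu$ of a monomial with $\Phi_{ds}^e(\mu P^l)=1$. Then
$T^e(\mu P^lJ)=J$ and $\mu P^lJ\in f^lS$.
\end{proof}

Let $S\subset\LL$ be big and generically of finite type. Suppose that $S$
is preserved by $\phi=T^e(u\,\cdot\,)$, where $u\neq0$. A valuation $w$ of
$\LL$ is \emph{admissible} if it is nonnegative on $S$ and
\begin{equation}\label{eq:P}
 w(a)>0\quad\Longrightarrow\quad w(\phi^j(a))\geq0\ \text{ for all }j\geq1.
\end{equation}

\begin{proposition}\label{prop:adm}
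\textup{(a)} If $w$ is admissible and $w(a)>0$, then
\[
 b(w)\leq\frac{w(u)}{q-1}+w(a).
\]
\textup{(b)} Suppose that $h\in\LL$ has $w(h)\geq0$ for all admissible
$w$. Then there is $0\neq f\in S$ such that, for every $\epsilon>0$, we
have $f^{\lceil\epsilon N\rceil}h^N\in S$ for all large $N$.
\end{proposition}

\begin{proof}
(a) Let $T(h)=1$ and $Q=q^j$. The map $\phi^j$ sends
$h^{(Q-1)/(p-1)}u^{-(Q-1)/(q-1)}a^{-Q}$ to $1/a$. By \eqref{eq:P}, this
element has value at most zero. Let $j\to\infty$ and use \eqref{eq:A} and
\eqref{eq:b}.

(b) Choose $f$ such that $S'=S[1/f]$ is regular and contains $h$, and such
that $\phi$ generates its $q^{-1}$-linear maps. We may assume that $f$ is
not a unit of $S$. For $a\in S'$ put
\[
 \cF(a)=\lim_{N\to\infty}\frac1N\sup\{i\in\Z:a^N\in f^iS\}.
\]
We must prove that $\cF(h)\geq0$. Suppose that $\cF(h)<0$.

The function $e^{-\cF}$ is a power-multiplicative ultrametric seminorm,
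with $\cF(1)=0$ and $\cF(fa)=\cF(a)+1$. It satisfies \eqref{eq:P}. Indeed,
if $\cF(a)>0$, the ideal $I=\{c\in S:ca^N\in S\text{ for all }N\}$
contains a power of $f$. The identity
$c\,\phi^j(a)a^N=\phi^j(c^{q^j}a^{1+Nq^j})$ shows that
$\phi^j(a)I\subset I$. Hence $\cF(\phi^j(a))\geq0$.

Let $\cG$ be any function with these properties, and let $\cG(g)<\infty$.
Consider the increasing limit
\[
 \cG_g(a)=\lim_{N\to\infty}\bigl(\cG(ag^N)-N\cG(g)\bigr).
\]
This is the smoothing procedure of \cite[\S1.3.2]{BGR}. It again defines a
power-multiplicative seminorm. The element $g$ and all multiplicative
elements of $\cG$ are multiplicative for $\cG_g$, with unchanged values.
Moreover $\cG_g$ satisfies \eqref{eq:P}. To see this, let $\cG_g(a)>0$ and
fix $j$. Choose $g_1=g^Nf^{-l}$ with $N$ large and $|\cG(g_1)|$
arbitrarily small. Then $\cG(ag_1^{q^j})>0$, so $\cG(g_1\phi^j(a))\geq0$,
and $\cG_g(\phi^j(a))\geq-\cG(g_1)$.

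All these properties pass to suprema of chains. By Zorn's lemma there is a
maximal such function $w\geq\cF_h$ for which $h$ is multiplicative with
value $\cF(h)$. Maximality gives $w_g=w$ whenever $w(g)<\infty$, so $w$ is
additive on products. By \eqref{eq:P}, the prime ideal
$\mathfrak p=\{w=\infty\}$ is preserved by $\phi$. Since $\phi$ is a
generator, $\mathfrak p\subset\mathfrak p^{[q]}$, so $\mathfrak p=0$. Thus
$w$ extends to a valuation of $\LL$. Clearing denominators by an element
$g_1^{q^j}$ as above shows that \eqref{eq:P} holds on all of $\LL$. So $w$
is admissible and $w(h)<0$, a contradiction.
\end{proof}

If $u=1$ and $e=1$, then Lemma~\ref{lem:jac} and part (b), with $N=q$
large, give
\begin{equation}\label{eq:Jh}
 w(h)\geq0\text{ for all admissible }w\quad\Longrightarrow\quad Jh\in S.
\end{equation}

\subsection{An extension principle}

In the applications of the next result, $G$ is a ring of residues and
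$\cG(a)$ measures the best lift of $a$.

\begin{proposition}\label{prop:ext}
Let $G\subset\bigoplus_{m\geq0}\omega_L^m[\tau^{\pm1}]$ be a graded ring
that is big, stable and generically of finite type. Let $\cG$ be a
function from its homogeneous elements to $\R\cup\{\infty\}$ such that
\[
 \cG(a+a')\geq\min\{\cG(a),\cG(a')\},\quad
 \cG(aa')\geq\cG(a)+\cG(a'),\quad \cG(Ta)\geq\cG(a)/p.
\]
Let $B\supset k$ be a set on which $\cG\geq0$. There are a homogeneous
element $0\neq J\in G$ and a constant $\lambda_0$ such that
$\cG(Ja)\geq-\lambda_0$ for every $a\in G$, of any weight $m$, satisfying
\begin{equation}\label{eq:extlc}
 w(a)+m\,b(w)\geq0\quad\text{whenever $w\geq0$ on $B$ and $b(w)<\infty$}.
\end{equation}
\end{proposition}

\begin{proof}
Choose a homogeneous $p$-basis $s_1,\dots,s_N$ of $\LL$ in $G$, and an
integer $l\geq0$ with $\cG(s_i)\geq-l$. Let $J$ be its Jacobian. For
$M\geq1$, let $S\subset G[z]$ be spanned by the elements $az^i$ with
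$i\geq0$ and $\cG(a)\geq-i/M$. This ring is big, stable and generically of
finite type. The $p$-basis $(s_1z^{Ml},\dots,s_Nz^{Ml},z)$ has Jacobian
$\pm Jz^{NMl+1}$.

Let $w$ be admissible for $S$. If $w(z)=0$, then $w\geq0$ on $G$. If
$w(z)>0$, then $b(w)\leq w(z)$ by Proposition~\ref{prop:adm}(a). In both
cases an element $a$ satisfying \eqref{eq:extlc} has $w(az^m)\geq0$. By
\eqref{eq:Jh}, $\cG(Ja)\geq-Nl-(m+1)/M$. Let $M\to\infty$.
\end{proof}

After changing $\lambda_0$, we may replace $J$ by any nonzero homogeneous
multiple.

\section{Finitely many divisors test log canonicity}\label{sec:finite}

\subsection{The induction}

In both of the following theorems, $k\subset K\subset L$ are function
fields and $n=\trdeg_kL$. The extension $L/K$ may be inseparable.

\begin{theorem}\label{thm:finite}
Let $Z$ be a projective model of $L/K$, and let $U\subset Z$ be a regular
dense open subset. There is a finite set $\mathcal E$ of divisors of $L/K$
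with the following property. Let $Z'\subset Z$ be open, and let $\xi$ be a
form of weight $m\geq0$ that is regular on $U\cap Z'$. If
$A_E(\xi)\geq0$ for all $E\in\mathcal E$ centered in $Z'$, then
$A_w(\xi)\geq0$ for all valuations $w$ centered in $Z'$.
\end{theorem}

\begin{theorem}\label{thm:bir}
There is an integer $m_0(n)\geq1$, depending only on $n$, with the
following property. Let $\cR\subset\bigoplus_{m\geq0}\omega_L^m$ be a big
stable graded $K$-algebra of forms that are lc over $K$, with
$\dim_K\cR_m<\infty$ for all $m$. Then the ratios of elements of $\cR_m$
generate $L$ for every $m\geq m_0(n)$.
\end{theorem}

Theorem~\ref{thm:pluri} is the case $K=k$ and
$\cR=\bigoplus H^0(V,mK_V)$. We prove the two theorems together by
induction on $n$. In this section we assume both in dimension $n-1$ and
prove Theorem~\ref{thm:finite} in dimension $n$. Put $r=\trdeg_KL$. There
is nothing to prove if $r=0$, so let $r\geq1$.

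We may shrink $U$ and blow up $Z$ outside $U$. First make $U$ the
complement of an ample divisor, and write $\cO(U)=K[g_1,\dots,g_l]$. Then
replace $Z$ by the normalized closure of $U$ in $Z\times(\PP^1)^l$. Put
$t_i=1/g_i$ for the $g_i$ that are transcendental over $K$. Now
$Z\setminus U$ is the union of the zero fibers of the morphisms
$t_i\colon Z\to\PP^1_K$. It is also the support of a very ample effective
divisor $H$, which we take to be at least each of these fibers.

For a form $\xi$ and $j\geq0$ put
\[
 A_w(\xi\tau^j)=A_w(\xi)+j\,w(H).
\]
A form $\xi$ that is regular on $U$ is a sum of products of functions $f$
and forms $db_1\wedge\dots\wedge db_n$, with $f,b_i\in\cO(U)$. Hence
\begin{equation}\label{eq:twist}
 A_w(\xi\tau^j)\geq0\quad\text{for all $w$, if $j$ is large}.
\end{equation}

\subsection{Vertices}

Fix $t=t_i$, and let $Z_{(t)}$ be the restriction of $Z$ to
$\Spec K[t]_{(t)}$. Call a divisor $E$ of $L/K$ \emph{vertical} if
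$\ord_Et>0$. Put
\[
 \cF(\eta)=\inf_{w(t)=1}A_w(\eta),\qquad
 \cF_E(\eta)=A_E(\eta)/\ord_Et,
\]
where $w$ runs over valuations of $L/K$. Let $\cB_{m,j}$ consist of those
$\eta\in K(t)\cdot H^0(U,\omega^m)\tau^j$ for which $\cF(\eta)>-\infty$
and $A_w(\eta)\geq0$ for all valuations of $L/K(t)$. By
\eqref{eq:contract} and \eqref{eq:twist}, the $K(t)$-algebra
$\cB=\bigoplus_{m,j\geq0}\cB_{m,j}$ is big and stable. So is its subring
$\cB^\circ=\{\cF\geq0\}$. We have
\begin{equation}\label{eq:lattice}
 \cB^\circ_{m,j}\subset H^0\bigl(Z_{(t)},m(K_Z+H)+jH\bigr),\qquad
 \dim_{K(t)}\cB_{m,j}=O((m+j)^{r-1}).
\end{equation}
On each $\cB_{m,j}$, the function $\cF$ takes finitely many values modulo
$\Z$, because elements with incongruent values are linearly independent.

For a vertical divisor $E$, let $G$ be the ring spanned by the initial
forms of elements of $\cB$. It is big and stable. It is generically of
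finite type, because all its coefficients are regular on one open subset
of $E$. Let $G_0\subset G$ be spanned by the initial forms of the elements
with $A_E=0$. For such an element $\xi\tau^j$ and a valuation $w$ of
$\kappa(E)/K$, put
\[
 A_w(\ini_E(\xi\tau^j))=A_w(\res_E(\xi/f^j)),
\]
where $f\in H^0(Z,H)$ generates $\cO(H)$ at the center of $w$. An element
of $G_0$ is \emph{lc} if all these numbers are nonnegative. An element
$a\in G$ is \emph{lc} if some $a^N\ini_E(t)^l$, with $N\geq1$ and
$l\in\Z$, is an lc element of $G_0$. Finally, let $G_0^\circ\subset G_0$
be spanned by the initial forms of the elements of $\cB^\circ$ with
$A_E=0$.

\begin{lemma}\label{lem:lift}
\textup{(a)} One finite set of divisors of $\kappa(E)/K$ tests whether an
element of $G_0$ is lc. The elements of $G_0^\circ$ are lc.

\textup{(b)} There are $0\neq J\in G_0$ and $\lambda_0$ with the following
property. If $\ini_E(\eta)$ is lc, then $J\ini_E(\eta)=\ini_E(\eta')$ for
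some $\eta'\in\cB$ with $\cF(\eta')\geq\cF_E(\eta)-\lambda_0$.

\textup{(c)} Let $\zeta=\dlog x$ for a $p$-basis $x$ of $\kappa(E)$. There
is $0\neq c\in G_0$ such that $a\zeta\in G_0^\circ$ for every lc element
$a\in cG_0$.
\end{lemma}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:finite} in dimension $n-1$ and
Lemma~\ref{lem:flag}.

For (b), apply Proposition~\ref{prop:ext} to
\[
 \cG(a)=\sup\{\cF(\eta)-\cF_E(\eta):\eta\in\cB,\ \ini_E(\eta)=a\}.
\]
Let $B$ consist of $K$, of $\ini_E(t)^{\pm1}$, and of the elements
$\ini_E(f\tau)$ with $f\in H^0(Z,H)$ and $A_E(f\tau)=0$. By \eqref{eq:b},
lc elements satisfy \eqref{eq:extlc}. A suitable multiple of $J$ lies in
$G_0$.

For (c), choose $c\in JG_0$ with $c\zeta\in G_0$. The function $\cG$ is
bounded below on the elements
$a^q\zeta=(Ja^{q-2})(a/J)(a\zeta)$, independently of $q$. Since
$T^e(a^q\zeta)=a\zeta$, we obtain $\cG(a\zeta)\geq0$. The supremum
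defining $\cG$ is attained, because the values of $\cF$ on $\cB_{m,j}$
form a discrete set.
\end{proof}

\begin{definition}
A vertical divisor $E$ is a \emph{vertex} if the lc elements of $G_0$
generate its fraction field. By Lemma~\ref{lem:lift}(a) and~(c), it is
equivalent to ask that $G_0^\circ$ generate this field.
\end{definition}

\begin{lemma}\label{lem:vertices}
There are finitely many vertices, and they include the components of the
fiber $t=0$ of $Z$.
\end{lemma}

\begin{proof}
Let $E$ be such a component. Choose a $p$-basis $x$ of $L$ with
$A_E(\dlog x)=0$. Choose $f\in H^0(Z,jH)$, not vanishing along $E$ as a
section, that clears the poles of $\dlog x$ on $U$. Then $f\tau^j\dlog x$
and the sections of $H$ lie in $\cB^\circ$. Their initial forms show that
$E$ is a vertex.

By \eqref{eq:lattice}, the module $\bigoplus_j\cB^\circ_{m,j}$ defines a
coherent sheaf $\mathcal A_m$ of rank one on $Z_{(t)}$. Let $E$ be any
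vertex, with center $z$. The residues of $\bigoplus_m\mathcal A_{m,z}$
form a big stable $\kappa(z)$-algebra with finite-dimensional graded
pieces. Its elements are lc over $\kappa(z)$ by Lemma~\ref{lem:lift}(a).
By Theorem~\ref{thm:bir} in dimension $n-1$, the ratios in weight
$m=m_0(n-1)$ generate $\kappa(E)$. Hence $E$ is a component of the closed
fiber of the normalized blowup of $\mathcal A_m$. This blowup does not
depend on $E$.
\end{proof}

Let $\cF'$ be the minimum of $\cF_E$ over all vertices, and put
$\cB'=\{\cF'\geq0\}\subset\cB$. Then $\cF\leq\cF'$. Our aim is to prove
equality.

\subsection{Finding an adjacent vertex}

\begin{lemma}\label{lem:adjacent}
If $E$ is a vertex, $\eta\in\cB'$ and $A_E(\eta)=0$, then $\ini_E(\eta)$
is lc.
\end{lemma}

\begin{proof}
These initial forms span a ring $G'$ with
$G_0^\circ\subset G'\subset G_0$. Suppose that they are not all lc. Take a
minimal finite set of divisors that tests the lc condition on $G'$, and
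let $F$ belong to it. There is $\xi\in\cB'$ with $A_E(\xi)=0$ and
$A_F(\ini_E\xi)<0$. We shall find a vertex $E'$ with $A_{E'}(\xi)<0$,
which is a contradiction.

\emph{Reduction to a surface.}
Choose $\zeta$ as in Lemma~\ref{lem:lift}(c) with $A_F(\zeta)=0$. We may
take the element $c$ of that lemma in $G'$. Apply Lemma~\ref{lem:facet} to
functions on $E$ that lift a transcendence basis of $\kappa(F)/K$, and
then apply Lemma~\ref{lem:lift}(c). We obtain
$s_0,\dots,s_{r-2}\in\cB^\circ$, of equal bidegree and positive weight,
such that
\[
 A_E(s_i)=0,\qquad A_F(\ini_Es_i)=0,
\]
and such that the ratios $x_i=s_i/s_0$, for $i\geq1$, have algebraically
independent images in $\kappa(F)$ over $K$. Put
$K_1=K(x_1,\dots,x_{r-2})$. By Lemma~\ref{lem:flag}, some vertical divisor
of $L/K_1$ has $A(s_0)=0$ and $A(\xi)<0$.

Choose a regular projective surface $Y$ over $K_1$, with function field
$L$, that maps to $Z$ and carries this divisor. Arrange that the supports
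of $\dv(s_0)$ and of the pullback of $H$ form a simple normal crossing
divisor $\Gamma$. Let $E_1,\dots,E_l$ be the vertical components of
$\Gamma$ with $A_{E_i}(s_0)=0$. Let $\cB''\subset\cB$ be defined by
$A_{E_i}\geq0$ for all $i$. It contains $\cB^\circ$ but not $\xi$. So a
minimal subfamily defining $\cB''$ has a member $E'$ with
$A_{E'}(\xi)<0$. By Lemma~\ref{lem:facet}, the initial forms of the
elements $\eta\in\cB''$ with $A_{E'}(\eta)=0$ generate the fraction field
of the ring $G_0$ attached to $E'$.

\emph{The divisor $E'$ is a vertex.}
Let $F'$ run through the finite set of Lemma~\ref{lem:lift}(a) for $E'$.
Since $E'$ is trivial on $K_1$, all $s_i$ have $A_{E'}=0$, and so
$A_{F'}(\ini_{E'}s_i)\geq0$. Consider those $F'$ with
$A_{F'}(\ini_{E'}s_0)=0$. There are two cases.

If $F'$ is nontrivial on $K_1$, it is nonnegative on $K[x]$ and positive
on some nonzero polynomial. Homogenizing gives an element
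$g_{F'}(s_0,\dots,s_{r-2})\in\cB^\circ$ with $A_{E'}=0$ whose initial form
has $A_{F'}>0$.

If $F'$ is trivial on $K_1$, it is a closed point of $E'\subset Y$. Near
this point $s_0$ is a unit times a monomial in the components of $\Gamma$.
Since its weight is positive, the point lies on a second component
$\Gamma'$, and $A_{\Gamma'}(s_0)=0$. Either $\Gamma'$ is one of the $E_i$,
or it is a divisor of $L/K(t)$. In both cases $A_{\Gamma'}\geq0$ on
$\cB''$. Near $E'$, elements of $\cB$ have poles only along $\Gamma$.
Therefore
\[
 A_{F'}(\ini_{E'}\eta)\geq A_{\Gamma'}(\eta)\geq0
 \qquad(\eta\in\cB'',\ A_{E'}(\eta)=0).
\]

Let $s$ be the product of $s_0$ and the elements $g_{F'}$ of the first
case. For every such $\eta$, the initial form of $s^N\eta$ is lc when $N$
is large. Hence $E'$ is a vertex.
\end{proof}

\subsection{Comparison of the two norms}

\begin{proposition}\label{prop:norms}
We have $\cF=\cF'$ on $\cB$.
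\end{proposition}

\begin{proof}
For a bidegree $\mathbf d$ write $h(\mathbf d)=\dim_{K(t)}\cB_{\mathbf d}$.
We first find a bidegree $\mathbf d_0$ with $\cB_{\mathbf d_0}\neq0$ and a
constant $c_1$ such that
\begin{equation}\label{eq:most}
 \cF\geq\cF'-c_1\ \text{ on a subspace of $\cB_{\mathbf d+\mathbf d_0}$
 of dimension $h(\mathbf d)$, for every $\mathbf d$}.
\end{equation}

Let $E_1,\dots,E_l$ be a minimal set of vertices defining $\cB'$, so that
$\cF'=\min\cF_{E_i}$. Take $J_i$ and a common $\lambda_0$ from
Lemma~\ref{lem:lift}(b). By minimality there are $e_i\in\cB'$ with
$\cF_{E_i}(e_i)=0$ and $\cF_{E_j}(e_i)>\lambda_0$ for $j\neq i$. We may
multiply $e_i$ by any element of $\cB^\circ$ with $A_{E_i}=0$. The
bidegrees of these elements form a semigroup that contains $(0,1)$ and
generates $\Z^2$. So we may assume that all $\ini_{E_i}(e_i)J_i$ have the
same bidegree $\mathbf d_0$.

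The vertices include the components of the closed fiber. Hence
$\cB'_{\mathbf d}$ is a finitely generated $K[t]_{(t)}$-module, and
$\cB_{\mathbf d}$ has an $\cF'$-orthogonal basis. Let $\eta$ belong to it.
For each $i$ with $\cF_{E_i}(\eta)=\cF'(\eta)$, the form
$\ini_{E_i}(\eta)$ is lc by Lemma~\ref{lem:adjacent}. Let $\eta_i$ be the
lift of $J_i\ini_{E_i}(\eta)$ from Lemma~\ref{lem:lift}(b), and put
$\widetilde\eta=\sum e_i\eta_i$, summed over these $i$. The graded ring of
$\cF'$ embeds in the product of the graded rings of the $E_i$. In this
product the class of $\widetilde\eta$ is the class of $\eta$ times a fixed
nonzerodivisor. Hence the elements $\widetilde\eta$ are again
$\cF'$-orthogonal. They satisfy
$\cF(\widetilde\eta)\geq\cF'(\widetilde\eta)-c_1$ for a fixed $c_1$, which
proves \eqref{eq:most}.

Suppose now that $v(t)=1$ and $A_v(\xi)<\cF'(\xi)$ for some $\xi\in\cB$.
The elements of $\cB'_{0,j}$ are sections of $jH$ on $Z_{(t)}$, so $\xi$
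has positive weight. Thus $v$ has finite log discrepancies. The function
$\delta=A_v-\cF'$ is invariant under $K(t)^\times$ and subadditive on
products, and $\delta(\xi)<0$.

Choose $x_1,\dots,x_{r-1}$, algebraically independent over $K(t)$, with
$x_i\tau\in\cB^\circ$ and $v(x_i)\geq0$. We claim that
\begin{equation}\label{eq:izumi}
 \delta(g\tau^N)\leq c_2N\qquad(0\neq g\in K(t)[x],\ \deg g\leq N,\ N\geq1).
\end{equation}
Scale $g$ so that its coefficients lie in $K[t]_{(t)}$ and the coefficient
of some $x^\nu$ is $1$. Then $\cF'(g\tau^N)\geq0$. Let $z$ be a $p$-basis
of $K$, let $\theta_0=dz\wedge dt\wedge dx$ on $K(t,x)$, and choose $q$
with $N<q\leq pN$. Then
$\Phi^e_{\theta_0}(g\,z^{q-1}t^{q-1}x^{q-1-\nu})=1$. By
\eqref{eq:contract}, $v(g)\leq(q-1)A_v(\theta_0)$. The last factor is
finite by Lemma~\ref{lem:finiteA}, and \eqref{eq:izumi} follows.

Fix $0\neq\eta_0\in\cB_{\mathbf d_0}$ and a large integer $M$. For
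$1\leq l\leq N$, every nonzero element $\xi^{MN}\eta_0^lg\tau^N$ with
$\deg g\leq N$ has $\delta\leq-N$. Let $\mathbf d_l$ be the bidegree of
these elements. If $N>c_1$, the space they form meets the subspace in
\eqref{eq:most} trivially. Hence
\[
 h(\mathbf d_l)-h(\mathbf d_l-\mathbf d_0)\geq\binom{N+r-1}{r-1}
 \qquad(1\leq l\leq N).
\]
Summing gives $h(\mathbf d_N)\geq N^r/(r-1)!$. Since
$|\mathbf d_N|=O(N)$, this contradicts \eqref{eq:lattice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite} in dimension $n$]
Let $\mathcal E$ be the set of vertices for all the $t_i$. Suppose first
that $\eta\in H^0(U,\omega^m)\tau^j$ has $A_E(\eta)\geq0$ for all
$E\in\mathcal E$. Valuations with $w(H)=0$ are centered in $U$ and give
$A_w(\eta)\geq0$. Let $\mu$ be the infimum of $A_w(\eta)/w(H)$ over the
others. It is finite by \eqref{eq:twist}.

Suppose that $\mu<0$, and take positive integers with $a/b>-\mu$. Then
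$\eta^b\tau^a$ belongs to the algebra $\cB$ of each $t_i$, and has
$\cF'\geq a$ there. Proposition~\ref{prop:norms} gives
\[
 bA_w(\eta)+a\,w(H)\geq a\max_iw(t_i)\geq a\,c_3\,w(H)
\]
for all $w$ with $w(H)>0$, where $c_3>0$ is fixed. Thus
$\mu\geq-(1-c_3)a/b$. Letting $a/b\to-\mu$ gives a contradiction. So
$A_w(\eta)\geq0$ for all $w$.

Now let $\xi$ and $w$ be as in the theorem. Choose $f\in H^0(Z,jH)$
vanishing on $Z\setminus Z'$ but not at the center of $w$. Apply the
preceding case to $(f\tau^j)^N\xi$ with $N$ large.
\end{proof}

\section{Uniform birationality}\label{sec:bir}

We now prove Theorem~\ref{thm:bir} in dimension $n$, using
Theorem~\ref{thm:finite} in dimension $n$ and Theorem~\ref{thm:bir} in
dimension $n-1$. For $n=0$ the proof ends in Section~\ref{sub:bounded} and
uses no induction hypothesis. We write $K_0$ for the given base field and
reserve $K$ for a larger one.

\subsection{The scale of the algebra}

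Let $M(q)$ be the least $M$ such that $\cR_M$ spans $\omega_L^M$ over
$L^q$, and put
\[
 \lambda=\liminf_{q\to\infty}M(q)/q.
\]
This is finite, because the ratios of some $\cR_m$ contain a $p$-basis.

\begin{lemma}\label{lem:scale}
If $m>(n+2)\lambda+1$, then $\cR_m$ contains elements $s_0,\dots,s_n$ whose
ratios $x_i=s_i/s_0$ form a $p$-basis of $L$.
\end{lemma}

\begin{proof}
Since $\cR$ is big, it is nonzero in all large weights. So we can choose
$q$ such that $\cR$ is nonzero in weight $q(m-1)+1-(n+2)M(q)$. Let
$(\cO,\fm)$ be the local ring at a general closed point of a smooth
$k$-model, and trivialize the canonical sheaf there. Finitely many
elements of $\cR_{M(q)}$ span $\cO/\fm^{[q]}$, and hence $\cO/\fm^q$.
Products of $n+2$ such elements span $\cO/\fm^{(n+2)(q-1)+1}$, which
surjects onto $\cO/(\fm^2)^{[q]}$. Thus elements of $\cR_{q(m-1)+1}$ span
this last quotient. Their images under $T^e$ lie in $\cR_m$ and span
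$\cO/\fm^2$.
\end{proof}

Fix such an $m$, prime to $p$ and at most $(n+2)\lambda+3$. Then
$s_0,\dots,s_n$ is a $p$-basis of $\LL$, with Jacobian
$\pm m\,s_0^{n+1}dx$. By Lemma~\ref{lem:jac}, $J=s_0^{n+1}dx$ lies in
$\cR$. Put
\[
 g=s_0J,\qquad\rho=(n+2)m+1,\qquad
 B_N=\cR_{N\rho}/g^N,\qquad B=\bigcup_NB_N.
\]
Here $\rho$ is the weight of $g$, and $1,x_1,\dots,x_n\in B_1$. For
$f\in B_{lq}$, the roots in \eqref{eq:roots} satisfy
\[
 f_\nu\,g^lJ=T^e\bigl(fg^{lq}\cdot x^{q-1-\nu}s_0^{(n+1)(q-1)}\cdot J\bigr).
\]
Each of the three factors on the right lies in $\cR$. Hence
\begin{equation}\label{eq:rootdeg}
 f\in B_{lq}\quad\Longrightarrow\quad f_\nu\in B_{l+1}.
\end{equation}
It follows that $B=K_0[B_2]$ and $B=\bigoplus B^px^\nu$. By Kunz's
theorem, $B$ is regular. Since $s_0$ and $J$ divide $g$, we also have
\begin{equation}\label{eq:unit}
 \cR[1/g]=B[(dx)^{\pm1}],\qquad s_0/(dx)^m\in B^\times.
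\end{equation}

The ratios of $\cR_{2\rho}$ generate $L$. By Lemma~\ref{lem:scale}, it now
suffices to bound $\lambda$ in terms of $n$. Suppose that there is a
sequence of algebras with $\lambda\to\infty$; the field $k$ and the prime
$p$ may vary. We usually suppress the index and pass to subsequences
freely. \emph{Bounded} means bounded along the sequence. Note that
$\rho\to\infty$ and that $\rho/\lambda$ is bounded.

\subsection{A fibration}

Let $\Omega/k$ be algebraically closed of infinite transcendence degree,
and put $B_\Omega=B\otimes_k\Omega$. A $k$-embedding
$\sigma\colon L\to\Omega$ defines a closed point of $\Spec B_\Omega$, with
ideal $\fm_\sigma$. All such points are conjugate under
$\operatorname{Aut}(\Omega/k)$. Let $\fb_a=\fb_a(\sigma)$ be the ideal
generated by $(B_2\otimes\Omega)\cap\fm_\sigma^a$, and let $\Bs_a(\sigma)$
be its zero set. The ideal is defined over $\sigma(L)$. It contains
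$(z-\sigma(z))^a$ for $z\in K_0$. Thus $\Bs_a(\sigma)$ lies in a geometric
fiber over $K_0$, which is of finite type over $\Omega$.

We have $\fm_\sigma^{(a+n)q}\subset(\fm_\sigma^a)^{[q]}$. So
\eqref{eq:roots} and \eqref{eq:rootdeg} give
\begin{equation}\label{eq:rootlemma}
 (B_q\otimes\Omega)\cap\fm_\sigma^{(a+n)q}\subset\fb_a^{[q]}.
\end{equation}
Let $f\in B_N\otimes\Omega$ have order $\mu>(a+n)N$ at $\sigma$. Apply
\eqref{eq:rootlemma} to $f^j$ with $j=\lceil(a+n)q/\mu\rceil$, and let
$q\to\infty$. We find that
\begin{equation}\label{eq:spread}
 f\text{ has order at least }\mu/(a+n)\text{ at every point of }\Bs_a(\sigma).
\end{equation}

The local dimension $\dim_\sigma\Bs_a(\sigma)$ is nondecreasing in $a$ and
at most $n$. By a diagonal argument, there are fixed integers $r$ and
$a\geq3$, and integers $a'\geq a(a+n)$ tending to infinity along the
sequence, such that
\[
 \dim_\sigma\Bs_a(\sigma)=\dim_\sigma\Bs_{a'}(\sigma)=r.
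\]
Let $V$ be an $r$-dimensional component of $\Bs_a(\sigma)$ through
$\sigma$, with prime ideal $I_V$. It is also a component of
$\Bs_{a'}(\sigma)$. Let $\sigma'\in V(\Omega)$ be generic over
$\overline{\sigma(L)}$. It is again an embedding of $L$. Put
\[
 K=\{f\in L:\sigma(f)=\sigma'(f)\}.
\]
This is the field of functions that are constant on $V$. It contains $K_0$
and is algebraically closed in $L$.

\begin{lemma}\label{lem:fibration}
The ideal $I_V$ is defined over $\sigma(L)^{1/q}$ for some $q$. Whenever
this holds, it is defined over $\sigma(K)^{1/q}$. In particular,
$\trdeg_KL=r$.
\end{lemma}

\begin{proof}
By \eqref{eq:spread}, $\Bs_a(\sigma')\subset\Bs_{a'}(\sigma)$. Let $V'$ be
an $r$-dimensional component of $\Bs_a(\sigma')$ through $\sigma'$. Let
$V''$ be the smallest closed set defined over $\overline{\sigma(L)}$ that
contains $V'$. It is irreducible and lies in $\Bs_{a'}(\sigma)$. It
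contains $\sigma'$, hence $V$ and $\sigma$. So its dimension is $r$, and
$V'=V''=V$.

Thus $V$ is the only $r$-dimensional component of $\Bs_a(\sigma')$ through
$\sigma'$. By conjugacy, it is also the only one of $\Bs_a(\sigma)$
through $\sigma$. It is therefore fixed by every automorphism of
$\Omega/k$ that sends $\sigma$ to $\sigma$ or to $\sigma'$. Such
automorphisms fix its field of definition pointwise. The first kind shows
that this field is purely inseparable over $\sigma(L)$. The second kind
shows that its intersection with $\sigma(L)$ lies in $\sigma(K)$. Finally,
$\sigma'$ is a generic point of $V$ over $\overline{\sigma(K)}$, so
$\trdeg_KL=r$.
\end{proof}

\subsection{The generic fiber is bounded}\label{sub:bounded}

The generic fiber over $K$ may be geometrically nonreduced. To bound this
effect we apply the next lemma twice. Let $\Lambda$ be $\sigma(L)$ or
$\sigma(K)$, and put $\fP=I_V\cap(B\otimes\Lambda)$. Let $\cO_\Lambda$ be
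the regular local ring of $B\otimes\Lambda$ at $\fP$, with residue field
$\kappa$. Let $\overline B_N$ be the image of $B_N\otimes\Lambda$ in
$\kappa$, and let $\cO$ be the local ring of $B_\Omega$ at $I_V$.

By Lemma~\ref{lem:fibration}, $\kappa\otimes_\Lambda\Omega$ has a single
associated prime. Hence
\begin{equation}\label{eq:inject}
 (\cO_\Lambda/\mathfrak q)\otimes_\Lambda\Omega\longrightarrow
 \cO/\mathfrak q\cO\quad\text{is injective for every $\fP$-primary }
 \mathfrak q.
\end{equation}

\begin{lemma}\label{lem:adjunction}
Suppose that $\fb_a^{[q_1]}\subset\fP B_\Omega$ for a bounded power
$q_1\geq1$ of $p$. Put $\delta=3(a+n)q_1/a'$, so that $\delta\to0$; we may
assume that $\delta\leq1$.

\textup{(a)} For all large $q$, there are $N\leq\delta q$ and
$u\in B_N\otimes\Lambda$ whose class generates the socle of
$\cO_\Lambda/\fP^{[q]}$.

\textup{(b)} If $f_1,\dots,f_r\in\overline B_2$ form a transcendence basis
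of $\kappa/\Lambda$, then $\overline B_{2r+7}$ spans $\kappa$ over
$\Lambda(f_1,\dots,f_r)$.
\end{lemma}

\begin{proof}
(a) Put $j=\lceil(a+n)qq_1/a'\rceil$. By \eqref{eq:rootlemma},
$\fb_{a'}^j\subset\fb_a^{[qq_1]}\subset\fP^{[q]}B_\Omega$. Choose $i$
maximal with $\fb_{a'}^i\cO\not\subset\fP^{[q]}\cO$. Then choose $l$
maximal with $\fb_{a'}^i\fP^l\cO\not\subset\fP^{[q]}\cO$. We have $i<j$.
Since $V$ is a component of $\Bs_{a'}(\sigma)$, the ideal $\fb_{a'}\cO$
contains a power of $\fP$. So $l$ has an upper bound independent of $q$.

Some product of $i$ generators of $\fb_{a'}$ and $l$ generators of $\fP$
is nonzero in $\cO/\fP^{[q]}\cO$, and it is annihilated by $\fP$. For
large $q$ it lies in $B_N\otimes\Omega$ with $N\leq\delta q$. Expand it in
a basis of $\Omega/\Lambda$. By \eqref{eq:inject}, one of the coefficients
is the required $u$.

(b) Let $z$ be a $p$-basis of $\Lambda$. The map
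$\psi=\Phi_{dx}^e\otimes\Phi_{dz}^e$ generates the $q^{-1}$-linear maps of
$B\otimes\Lambda$. In $\cO_\Lambda$ we have $u\fP\subset\fP^{[q]}$ and
$u\notin\fP^{[q]}$. By Fedder's lemma \cite{Fed}, $\psi(u\,\cdot\,)$
therefore induces a nonzero $q^{-1}$-linear map $\phi$ on $\kappa$. By
\eqref{eq:rootdeg}, $\phi(\overline B_M)\subset\overline B_{M/q+3}$, with
indices rounded down. Hence
$\phi^j(\overline B_M)\subset\overline B_{M/q^j+6}$.

Some $\overline B_M$ spans $\kappa$ over $\Lambda(f)$. Then
$\overline B_{M+2rq^j}$ spans $\kappa$ over $\Lambda(f)^{q^j}$. Apply the
surjective map $\phi^j$ with $q^j\geq M$.
\end{proof}

\begin{proposition}\label{prop:fiber}
We have $r\geq1$. The dimension of $W=KB_2$ over $K$ is bounded, and so is
$[L:K(f_1,\dots,f_r)]$ for all transcendence bases contained in $W$.
Moreover, $S=K\cR$ is preserved by a map $T^e(u\,\cdot\,)$, where
$0\neq u\in S$ has weight at most $\delta\rho q$ and $\delta\to0$.
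\end{proposition}

\begin{proof}
First take $\Lambda=\sigma(L)$. Since $\fb_a$ is defined over $\Lambda$,
Lemma~\ref{lem:adjunction} applies with $q_1=1$. By \eqref{eq:spread}, an
element of $B_N\otimes\Lambda$ of order greater than $(a+n)N$ at $\sigma$
lies in $\fP$. So $\dim_\Lambda\overline B_N$ is bounded for each fixed
$N$, and part (b) bounds $[\kappa:\Lambda(f)]$.

Put $\Lambda_j=\Lambda^{1/p^j}$. By Mac Lane's criterion, the degree
$[\kappa\Lambda_j:\Lambda_j(f)]$ drops by a factor of at least $p$ at each
step until $\kappa\Lambda_j/\Lambda_j$ is separable. Hence $I_V$ is defined
over $\Lambda^{1/q_1}$ for a bounded $q_1$. By Lemma~\ref{lem:fibration},
it is defined over $\sigma(K)^{1/q_1}$.

Now take $\Lambda=\sigma(K)$, identified with $K$. Then $\kappa=L$,
$\overline B_N=KB_N$ and $I_V^{[q_1]}\subset\fP B_\Omega$. So
Lemma~\ref{lem:adjunction} applies again. By \eqref{eq:spread}, an element
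of $B_N\otimes\Omega$ of order greater than $(a+n)(N+nq_1)$ at $\sigma$
lies in $I_V^{[q_1]}\cO\subset\fP\cO$. By \eqref{eq:inject},
$\dim_KKB_N$ is bounded for each fixed $N$. Part (b) bounds the degrees.

Let $z$ be a $p$-basis of $K$. We have
$\cO_\Lambda/\fP^{[q]}=L\otimes_{K^q}K$, and its socle is generated by
\[
 \prod_i(z_i\otimes1-1\otimes z_i)^{q-1}=\sum_\nu z^\nu\otimes z^{q-1-\nu}.
\]
The element from part (a) is $u_0$ times this generator, with
$u_0\in L^\times$. It also lies in $\bigoplus_\nu K^qB_N\otimes z^\nu$.
Comparing coefficients gives
\[
 u_0K\subset K^qB_N.
\]
Hence $u=u_0g^N$ lies in $S$, and
$T^e(uS)\subset T^e(K^q\cR)\subset S$.

If $r=0$, then $K=L$, and $\cR_{N\rho}$ spans over $L^q$. This holds for
all large $q$, so $\lambda\leq\delta\rho$. That is impossible, since
$\rho/\lambda$ is bounded.
\end{proof}

\subsection{A fixed polyhedron}

Let $Z_0$ be the projective closure of $\Spec K[W]$ in the embedding given
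by $W$. Let $Z$ be its normalization, and let $H$ be the divisor at
infinity. A general choice of $f_1,\dots,f_r\in W$ gives a finite map
$Z\to\PP^r_K$. Hence $\deg Z=H^r$ is bounded. Applying
\eqref{eq:roots} and \eqref{eq:rootdeg} to powers shows that
\begin{equation}\label{eq:poles}
 KB_N\subset H^0(Z,(n+1)NH).
\end{equation}

The monomials in $W$ of degree at most $\deg Z$ span $L$ over $K(f)$. So
$h^0(NH)\geq\deg Z\cdot\binom{N-\deg Z+r}{r}$. The second coefficient of
the Hilbert polynomial now gives $K_Z\cdot H^{r-1}\leq2(\deg Z)^2$. The
divisor $\dv(dx)+(n+1)H$ is effective, and it therefore has bounded
degree. Renumber so that $x_1\notin K$. Let $\Sigma$ be the pullback of a
hypersurface of bounded degree in $\PP^r_K$ that contains the images of
$H$, $\dv(dx)$ and $\dv(x_1)$. Put $U=Z\setminus\Sigma$.

Let $\mathcal L$ be the algebra of those forms in $\cO(U)[dx]$ that are lc
over $K$. It is stable, has finite-dimensional pieces, and contains $S$ by
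\eqref{eq:unit}. By Theorem~\ref{thm:finite}, it is defined inside
$\cO(U)[dx]$ by the inequalities $A_E\geq0$ for $E$ in a finite set
$\mathcal E$. Take $\mathcal E$ minimal.

\begin{lemma}\label{lem:boundedE}
The integers $\ord_E\Sigma$ and $A_E(dx)$, for $E\in\mathcal E$, are
bounded.
\end{lemma}

\begin{proof}
The residues of $\mathcal L$ along $E$ form a stable algebra. It is big by
Lemma~\ref{lem:facet}. Its elements are lc over $K$ by
Lemma~\ref{lem:flag} and Theorem~\ref{thm:finite}. Put $m_0=m_0(n-1)$. By
induction, there are forms $h_i(dx)^{m_0}\in\mathcal L$, for $0\leq i<r$,
with $A_E=0$, such that the residues of $h_1/h_0,\dots,h_{r-1}/h_0$ are
algebraically independent over $K$.

The $h_i$ lie in $H^0(Z,l\Sigma)$ for a bounded $l\geq1$. If $h$ lies in
this space and $\ord_Eh\neq0$, then
\[
 |\ord_Eh|\leq[L:K(h_1/h_0,\dots,h_{r-1}/h_0,h)],
\]
since the left side is a ramification index of this extension. The right
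side is bounded by B\'ezout's theorem. Apply this to $h_0$ and to the
sections of the base-point-free divisor $\Sigma$.
\end{proof}

The reduced geometric fiber of $Z_0$ is an integral variety of bounded
degree in a projective space of bounded dimension. It is defined over
$K^{1/q_1}$. Such varieties, together with a hypersurface of bounded
degree, are parametrized by a scheme of finite type over $\Z$. Every
projective variety over an algebraically closed field has a smooth
projective alteration \cite[Theorem~4.1]{dJ}. Apply this at geometric
generic points of the parameter scheme, spread out over a finite cover,
and use Noetherian induction. We obtain the following data:
\begin{itemize}
\item a smooth projective geometrically connected variety $Y$ over a
finite extension $K'$ of $K$, with a very ample effective divisor $H_Y$;
\item a generically finite morphism $Y\to Z$ with $[K'(Y):L]$ bounded;
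\item geometrically irreducible prime divisors $\Sigma_1,\dots,\Sigma_s$
whose union is the preimage of $\Sigma$.
\end{itemize}
The number $s$ and the intersection numbers of $H$, $H_Y$ and the
$\Sigma_j$ take finitely many values. We may assume that they are
constant.

Identify $\beta\in\R^s$ with $\sum\beta_j\Sigma_j$. By the Hodge index
theorem, the subspace of numerically trivial $\beta$ is determined by
these numbers, so it is a fixed rational subspace. For a valuation $w$ of
$L/K$ and an extension $\widetilde w$ to $K'(Y)$, put
\[
 \ell_{\widetilde w}(\beta)=A_w(dx)+\widetilde w(\beta).
\]
There is a fixed integer $e_0\geq1$ such that $\ell_{\widetilde w}$ has
coefficients in $e_0^{-1}\Z$ whenever $w$ is trivial or an integer
multiple of a divisor. Let
\[
 P=\{\beta\equiv0:\ell_{\widetilde w}(\beta)\geq0
 \text{ for all $\widetilde w$ extending some }E\in\mathcal E\}.
\]
By Lemma~\ref{lem:boundedE}, there are finitely many possibilities for
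this rational polyhedron. We may assume that it is fixed. By
\eqref{eq:unit}, it contains the two distinct rational points
\[
 \alpha=\tfrac1m\dv_Y\bigl(s_0/(dx)^m\bigr),\qquad
 \alpha'=\tfrac1m\dv_Y\bigl(s_1/(dx)^m\bigr).
\]

\begin{lemma}\label{lem:max}
Let $\mathcal W\cup\{w_0\}$ be a set of valuations of $\LL$ that are
nonnegative on $S$. Suppose that every form of positive weight on which
all $w\in\mathcal W$ are nonnegative also has $w_0\geq0$. Let $\eta$ be a
positive rational power of a form of positive weight, and let
$\beta\equiv0$ be rational. If $w(\eta)+\widetilde w(\beta)\geq0$ for all
$w\in\mathcal W$ and all extensions $\widetilde w$ of $w|_L$, then the
same holds for $w_0$.
\end{lemma}

\begin{proof}
Choose a homogeneous $0\neq f\in S$ that multiplies into $S$ the
coefficients of the minimal polynomials over $L$ of a basis of
$H^0(Y,H_Y)$. Then $\widetilde w(H_Y)\leq w(f)$ for all $w$ nonnegative on
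$S$. For rational $\epsilon>0$, the divisor $\epsilon H_Y-\beta$ is ample.
For sufficiently divisible $N$, choose a section $h$ of
$N(\epsilon H_Y-\beta)$ that generates at the center of $\widetilde w_0$.

For $w\in\mathcal W$ and every $\widetilde w$, we have
$\widetilde w(h)\geq-Nw(\eta f^\epsilon)$. Let $c_i$ be the $i$-th
coefficient of the minimal polynomial of $h$ over $L$. Then every
$w\in\mathcal W$ is nonnegative on $c_i(\eta f^\epsilon)^{Ni}$, and hence
so is $w_0$. Therefore
\[
 -Nw_0(\eta f^\epsilon)\leq\widetilde w_0(h)\leq N\widetilde w_0(\beta).
\]
Let $\epsilon\to0$.
\end{proof}

As a first application, take $\eta=dx$. Let $\mathcal W$ consist of the
valuations given on forms by $A_E$, for $E\in\mathcal E$, and by
$h(dx)^i\mapsto\ord_\Gamma h$, for prime divisors $\Gamma\subset U$. Let
$w_0$ be given by $A_w$, where $A_w(dx)<\infty$. We conclude that
\begin{equation}\label{eq:Pnonneg}
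 \ell_{\widetilde w}\geq0\text{ on }P\quad\text{for every valuation $w$ of }L/K.
\end{equation}

\subsection{The contradiction}

Let $\mathcal M$ be the monoid of affine functions on $\R^s$ that have
coefficients in $e_0^{-1}\Z$ and are nonnegative on $P$. It is finitely
generated by Gordan's lemma. Restore the index $i$ of the sequence, and
consider the ideals
\[
 I_i=\{\ell\in\mathcal M:\ell(\alpha_i)\geq1,\ \ell(\alpha_i')\geq1\}.
\]
Maclagan's theorem \cite[Theorem~1.1]{Mac} says that a polynomial ring has
no infinite antichain of monomial ideals. Strictly ascending chains are
finite as well. Writing $\mathcal M$ as a quotient of a free monoid, we
may therefore pass to a subsequence with $I_1\supset I_2\supset\cdots$.
Let $\beta$ be either $\alpha_1$ or $\alpha_1'$. Then
\begin{equation}\label{eq:chain}
 \ell(\beta)\geq1\quad\text{for all $i$ and all }\ell\in I_i.
\end{equation}
We shall prove that $\alpha_i\to\beta$. Since $\alpha_1\neq\alpha_1'$,
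this is the desired contradiction.

Work with the $i$-th member of the sequence. Let $w$ be admissible for $S$
and the map of Proposition~\ref{prop:fiber}. Put
$\upsilon=w(u)/(q-1)\geq0$ and $\eta=u^{1/(q-1)}dx$. We claim that
\begin{equation}\label{eq:claim}
 w(\eta)+\widetilde w(\beta)
 =\ell_{\widetilde w}(\beta)-b(w)+\upsilon\geq0.
\end{equation}
If $b(w)\leq\upsilon$, this follows from \eqref{eq:Pnonneg}. Otherwise
Proposition~\ref{prop:adm}(a) shows that $w$ is discrete. Normalize its
value group to be $\Z$; then $0<b(w)\leq\upsilon+1$. By
Lemma~\ref{lem:finiteA}, $w|_L$ is trivial or an integer multiple of a
divisor. So $b(w)$ is an integer, $b(w)\geq1$, and
$\ell_{\widetilde w}\in\mathcal M$. By \eqref{eq:b},
\[
 \ell_{\widetilde w}(\alpha_i)=w(s_0)/m+b(w)\geq1,
\]
and likewise for $\alpha_i'$. Thus $\ell_{\widetilde w}\in I_i$, and
\eqref{eq:claim} follows from \eqref{eq:chain}.

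By Proposition~\ref{prop:adm}(b) and Lemma~\ref{lem:max}, the inequality
$w_0(\eta)+\widetilde w_0(\beta)\geq0$ now holds for every valuation $w_0$
that is nonnegative on $S$.

Fix $j$. By \eqref{eq:poles} and the bounds on intersection numbers, there
is a fixed $c_4$ with $|\ord_{\Sigma_j}f|\leq c_4N$ for all
$0\neq f\in KB_N$. Extend $\ord_{\Sigma_j}|_L$ to a valuation $w_0$ of
$\LL$, compatible with the grading, by setting $w_0(g)=c_4$. For
$0\neq\xi\in S$ of weight $M$ we have $\xi^\rho/g^M\in KB_M$. Hence
$0\leq w_0(\xi)\leq2c_4M/\rho$. Taking $\widetilde w_0=\ord_{\Sigma_j}$
gives
\[
 0\leq w_0(\eta)+\beta_j
 =\beta_j-\alpha_{i,j}+\frac{w_0(s_0)}m+\frac{w_0(u)}{q-1}
 \leq\beta_j-\alpha_{i,j}+\frac{2c_4}\rho+4c_4\delta.
\]
The last two terms tend to zero. This holds for every $j$, and
$(\beta-\alpha_i)\cdot H_Y^{r-1}=0$. Hence $\alpha_i\to\beta$. This
completes the proofs of Theorems~\ref{thm:finite}, \ref{thm:bir}
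and~\ref{thm:pluri}.\qed

\section{Proof of the uniform Frobenius test}\label{sec:proof}

\subsection{The gap below one}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We may assume that $n\geq1$, that $X$ is local and that $D=\dv(t)$. Put
$m_0=m_0(n-1)$. Suppose that $(X,D)$ is not log canonical. Inside the
stable ring $\bigoplus_{m\geq0}H^0(m(K_X+D))$, consider the forms with
$A_w\geq0$ for all $w$ centered on $X$. They make up a proper subring,
which is big and stable. By Theorem~\ref{thm:finite}, it is defined by
finitely many divisors over $X$. Let $E$ belong to a minimal such set.
Then
\[
 a=-A(E;X,D)>0.
\]

Localize at the center $x$ of $E$. The residues of the subring along $E$
form a stable $\kappa(x)$-algebra with finite-dimensional pieces. It is
big by Lemma~\ref{lem:facet}. Its elements are lc over $\kappa(x)$ by
Lemma~\ref{lem:flag} and Theorem~\ref{thm:finite}. By
Theorem~\ref{thm:bir}, there are sections $\xi_0,\dots,\xi_{n-1}$ of
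$m_0(K_X+D)$ with $A_E(\xi_i)=0$ whose ratios restrict to a $p$-basis of
$\kappa(E)$.

Put $A=A(E;X,0)$, so that $\ord_Et=A+a$. On the stable ring
$\bigoplus_{m\in\Z}H^0(mK_X)$, the function
\[
 o(\eta)=A_E(\eta)-mA\qquad(\eta\text{ of weight }m)
\]
is nonnegative, and $o(t^{m_0}\xi_i)=m_0a$. The pairs $(m,A_E(\eta))$ form
a semigroup that generates $\Z^2$. It contains $\pm(l,lA)$, where $l$ is
the Cartier index of $K_X$. So it contains all lattice points at which $o$
is large enough. The lattice point $(1,\ord_Et)$ has $o=a$. Hence every
class modulo $q$ is represented by some $\eta$ with $o(\eta)\leq qa+O(1)$.

Let $\mu$ range over the monomials of degree $(n-1)(q-1)$ in the
$t^{m_0}\xi_i$. Choose $\eta$ as above so that $\eta\mu$ has weight
$\equiv1$ and $A_E(\eta\mu)\equiv0$ modulo $q$. By \eqref{eq:roots},
$T^e(\ini_E(\eta\mu))\neq0$ for some $\mu$. For this $\mu$,
\[
 0\leq o(T^e(\eta\mu))=\frac{o(\eta\mu)}q-\Bigl(1-\frac1q\Bigr)A.
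\]
Letting $q\to\infty$ gives $A\leq a+(n-1)m_0a\leq nm_0a$, which is
\eqref{eq:intro}. For $\gamma\leq1$ we obtain
\[
 A(E;X,\gamma D)=(1-\gamma)A-\gamma a\leq\bigl((1-\gamma)nm_0-\gamma\bigr)a.
\]
This is negative if $\gamma>1-1/N(n)$, where $N(n)=nm_0+1$.
\end{proof}

\subsection{Points of the closed fiber}

Call a family $X\to C$ \emph{relatively normal} if $X$ is normal, $D$ is
reduced, and the generic fiber is geometrically normal.

\begin{lemma}\label{lem:normal}
Let $X\to C$ be relatively normal. Then every finite base change $X'$ is
relatively normal, and $\omega^{[m]}_{X'/C'}$ is the pullback of
$\omega^{[m]}_{X/C}$. In particular, $K_{X'}$ is $\Q$-Cartier if and only
if $K_X$ is.
\end{lemma}

\begin{proof}
The morphism $X\to C$ is smooth outside a closed set of codimension at
least two. The map $X'\to X$ is faithfully flat with zero-dimensional
fibers. So $X'$ satisfies $R_1$ and $S_2$. The sheaves in question are
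pushed forward from the smooth loci, and this commutes with flat base
change.
\end{proof}

\begin{proposition}\label{prop:closed}
Let $X\to C$ be relatively normal, with $K_X$ $\Q$-Cartier, and let
$x\in D$. Let $X'$ and $X''$ be two finite base changes, and identify
their closed fibers with $D$. If $(X'',D'')$ is log canonical at $x$, then
so is $(X',D')$.
\end{proposition}

\begin{proof}
Let $E$ be a component of $D$ through $x$. Let $G$ be the ring of
restrictions of $\bigoplus_{m\geq0}\omega^{[m]}_{X/C,x}$ to the generic
point of $E$. By Lemma~\ref{lem:normal}, it is the ring of residues along
$E$ of $\bigoplus_m\cO(m(K_{X'}+D'))_x$, and likewise for $X''$. It is big,
stable and generically of finite type. Apply Lemma~\ref{lem:flag} on $X''$
and then Theorem~\ref{thm:finite} on $E$. This shows that all elements of
$G$ satisfy \eqref{eq:extlc} with $B=\cO_{E,x}$.

Suppose that a divisor $F$ over $\Spec\cO_{X',x}$ has $A(F;X',D')<0$. By
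Lemma~\ref{lem:flag}, we may assume that its center is $x$. For $a\in G$
of weight $m$, let $\cG(a)$ be the supremum of $A_F(\xi)$ over all lifts
$\xi\in\cO(m(K_{X'}+D'))_x$ of $a$. Proposition~\ref{prop:ext} applies.

Let $\xi_0$ generate a Cartier multiple of $K_{X'}+D'$, so that
$A_F(\xi_0)<0$. Replacing $J$ by a power, write
$J=\bar f\,(\res_E\xi_0)^l$ with $0\neq\bar f\in\cO_{E,x}$. The function
$\cG$ is bounded below on all the elements $J(\res_E\xi_0)^N$. So $\bar f$
has lifts $f_N\in\cO_{X',x}$ with $\ord_Ff_N\to\infty$. By Izumi's theorem
\cite{Rees}, a divisorial valuation centered at the maximal ideal of a
normal excellent local ring is bounded by a multiple of the order
function. Hence $\bar f\in\bigcap_j\fm_x^j\cO_{E,x}=0$, a contradiction.
\end{proof}

\subsection{The generic fiber}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $q(d)=N(d+1)+1$. The implications (i)$\Rightarrow$(ii) and
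(ii)$\Rightarrow$(iii) are clear. Assume (iii), and write $q=p^n$.

The scheme $X$ is normal by faithfully flat descent. The fiber
$D\cong D_n$ is reduced, being a Cartier divisor with coefficients one on
a normal scheme. Since $n\geq1$, the generic fiber is normal over
$k(C)^{1/p}$, hence geometrically normal. So the family is relatively
normal, and $K_X$ is $\Q$-Cartier by Lemma~\ref{lem:normal}. Let $X'$ be a
finite base change. By Proposition~\ref{prop:closed}, $(X',D')$ is log
canonical at every point of $D'$. It remains to treat the divisors over
$X'$ that dominate $C'$.

Let $\Omega$ be an algebraic closure of $k(C')$. The inclusion
$k(C)\subset\Omega$ defines a closed point of $\overline C\times_k\Omega$.
Let $\mathcal C$ be the local scheme at this point. If $t$ is a
uniformizer on $C$ and $s$ is its image in $\Omega$, then $t-s$ is a
uniformizer on $\mathcal C$. Put $\mathcal X=X\times_C\mathcal C$. This is
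a relatively normal family over the ground field $\Omega$. Denote its
closed fiber by $\mathcal D$.

Its Frobenius pullback $\mathcal X_n$ is a localization of
$X_n\times_k\Omega$, with base parameter $z=(t-s)^{1/q}$. Let $w$ be a
divisorial valuation over $\mathcal X_n$. Its restriction to $k(X_n)$ is a
valuation centered on $X_n$, and it has nonnegative log discrepancy by
Theorem~\ref{thm:finite}. By \eqref{eq:A}, the log discrepancy of $w$ is
at least that of its restriction. So $\mathcal X_n$ is log canonical.
Applying Lemma~\ref{lem:frob} at each of the $n$ stages, with one
normalization of $w$ throughout, we get
\[
 A(w;\mathcal X,\mathcal D)\geq A(w;\mathcal X_n,\mathcal D_n)
 \geq-w(z)=-\frac{w(t-s)}q.
\]
Every divisor over $\mathcal X$ arises from such a $w$. Thus
$(\mathcal X,(1-1/q)\mathcal D)$ is log canonical. Since $q>N(d+1)$,
Theorem~\ref{thm:gap} shows that $(\mathcal X,\mathcal D)$ is log
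canonical.

The same construction applied to $X'\to C'$ gives a finite base change
$\mathcal X'$ of $\mathcal X$. By Proposition~\ref{prop:closed},
$\mathcal X'$ is log canonical at every point of its closed fiber. That
fiber is the geometric generic fiber of $X'$. Let $E$ be a divisor over
$X'$ that dominates $C'$. Then $E\times_k\Omega$ is a divisor over
$\mathcal X'$ with the same log discrepancy, and its center meets the
closed fiber. Hence $A(E;X',D')\geq0$. This proves (i).
\end{proof}

Corollary~\ref{cor:first} is the case $n=1$.

\subsection{The remaining question}

The proof of Theorem~\ref{thm:bir} is by contradiction, so it gives no
explicit value of $q(d)$. The only quantitative information obtained here
is the lower bound of Proposition~\ref{prop:example}. Those examples, and
the conjectural optimal gap for complex singularity exponents \cite{Kol},
suggest the following question, which we do not settle.

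\begin{question}
For $d\geq2$, does Theorem~\ref{thm:main} hold with $q(d)=s_{d+1}$, that
is, with the values $7,43,1807,\dots$?
\end{question}

\begin{thebibliography}{HMX14}

\bibitem[BP26]{BP}
M.~Benozzo and Q.~Posva,
\emph{Base-change of locally stable families in positive characteristic},
preprint (2026), arXiv:2607.22106.

\bibitem[Bir16]{Bir}
C.~Birkar,
\emph{Existence of flips and minimal models for $3$-folds in char $p$},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 169--212.

\bibitem[BMS08]{BMS}
M.~Blickle, M.~Musta\c t\u a and K.~E.~Smith,
\emph{Discreteness and rationality of $F$-thresholds},
Michigan Math. J. \textbf{57} (2008), 43--61.

\bibitem[BGR84]{BGR}
S.~Bosch, U.~G\"untzer and R.~Remmert,
\emph{Non-Archimedean Analysis},
Grundlehren Math. Wiss., vol.~261, Springer, Berlin, 1984.

\bibitem[Can20]{Can}
E.~Canton,
\emph{Berkovich log discrepancies in positive characteristic},
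Pure Appl. Math. Q. \textbf{16} (2020).

\bibitem[dJ96]{dJ}
A.~J.~de Jong,
\emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[Eke88]{Eke}
T.~Ekedahl,
\emph{Canonical models of surfaces of general type in positive
characteristic}, Publ. Math. IH\'ES \textbf{67} (1988), 97--144.

\bibitem[Fed83]{Fed}
R.~Fedder,
\emph{$F$-purity and rational singularity},
Trans. Amer. Math. Soc. \textbf{278} (1983), 461--480.

\bibitem[HM06]{HM}
C.~D.~Hacon and J.~McKernan,
\emph{Boundedness of pluricanonical maps of varieties of general type},
Invent. Math. \textbf{166} (2006), 1--25.

\bibitem[HMX13]{HMX1}
C.~D.~Hacon, J.~McKernan and C.~Xu,
\emph{On the birational automorphisms of varieties of general type},
Ann. of Math. \textbf{177} (2013), 1077--1111.

\bibitem[HMX14]{HMX2}
C.~D.~Hacon, J.~McKernan and C.~Xu,
\emph{ACC for log canonical thresholds},
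Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[HH02]{HH}
M.~Hochster and C.~Huneke,
\emph{Comparison of symbolic and ordinary powers of ideals},
Invent. Math. \textbf{147} (2002), 349--369.

\bibitem[HZ26]{HZ}
Z.~Hu and R.~Zong,
\emph{On base change of local stability in positive characteristics},
arXiv:2001.04083, version dated November 6, 2026.

\bibitem[HK03]{HK}
J.-M.~Hwang and J.~Keum,
\emph{Seshadri-exceptional foliations},
Math. Ann. \textbf{325} (2003), 287--297.

\bibitem[Kaw07]{Kaw}
M.~Kawakita,
\emph{Inversion of adjunction on log canonicity},
Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[Kol08]{Kol}
J.~Koll\'ar,
\emph{Which powers of holomorphic functions are integrable?},
preprint (2008), arXiv:0805.0756.

\bibitem[Lip78]{Lip}
J.~Lipman,
\emph{Desingularization of two-dimensional schemes},
Ann. of Math. \textbf{107} (1978), 151--207.

\bibitem[Mac01]{Mac}
D.~Maclagan,
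\emph{Antichains of monomial ideals are finite},
Proc. Amer. Math. Soc. \textbf{129} (2001), 1609--1615.

\bibitem[MS14]{MS}
M.~Musta\c t\u a and K.~Schwede,
\emph{A Frobenius variant of Seshadri constants},
Math. Ann. \textbf{358} (2014), 861--878.

\bibitem[Pos26]{Pos}
Q.~Posva,
\emph{Local stability of Frobenius and Artin--Schreier base-change:
a comparison}, preprint (2026), arXiv:2608.24256.

\bibitem[Ree89]{Rees}
D.~Rees,
\emph{Izumi's theorem}, in \emph{Commutative Algebra (Berkeley, 1987)},
Math. Sci. Res. Inst. Publ., vol.~15, Springer, New York, 1989, 407--416.

\bibitem[Sat23]{Sat}
K.~Sato,
\emph{General hyperplane sections of log canonical threefolds in positive
characteristic}, arXiv:2303.14599.

\bibitem[Sch09]{Sch}
K.~Schwede,
\emph{$F$-adjunction},
Algebra Number Theory \textbf{3} (2009), 907--950.

\bibitem[Tak06]{Tak}
S.~Takayama,
\emph{Pluricanonical systems on algebraic varieties of general type},
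Invent. Math. \textbf{165} (2006), 551--587.

\bibitem[Tem16]{Tem}
M.~Temkin,
\emph{Metrization of differential pluriforms on Berkovich analytic
spaces}, in \emph{Nonarchimedean and Tropical Geometry},
Simons Symposia, Springer, 2016, 195--285.

\bibitem[Tsu07]{Tsu}
H.~Tsuji,
\emph{Pluricanonical systems of projective varieties of general type II},
Osaka J. Math. \textbf{44} (2007), 723--764.

\end{thebibliography}
\end{document}
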